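\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{obs}[lem]{Observation}
\theoremstyle{definition}
\newtheorem{rmk}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\ep}{\varepsilon}
\newcommand{\lm}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\si}{\sigma}
\newcommand{\ind}{\mathbf 1}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\Capa}{Cap}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\supp}{supp}

\title{A Formula for Persistence and Ball Probabilities\\ of Gaussian Stationary Fields}
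\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $f$ be a centered Gaussian stationary field on $\R^d$ whose covariance is H\"older continuous and is $o(\log^{-4}|t|)$ at infinity. Nothing else is assumed about the spectral measure, which may be purely singular. We compare the logarithm of the probability that $f$ stays in a given interval or half-line, throughout a large domain, with the value of a deterministic minimization problem over shifts and contractions of $f$. Up to an arbitrarily small change of the barrier and the domain, the two always have the same order, and they are asymptotically equal whenever the corresponding exponent is zero or infinite.

The same estimates yield new decay laws for singular spectra. The random plane wave stays above $-u$, or inside $[-u,u]$, on a disc of radius $T$ with probability $\exp\{-T(\log\log T+\log\frac{2}{eu^2}+o(1))\}$. For a Cantor spectrum of dimension $\al$, the logarithm of the probability has order $T^\al(\log\log T)^{2-\al}$. For a spectral singularity at the origin, we find the leading constant in the presence of a singular continuous component.
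\end{abstract}

\section{Introduction}

Let $f$ be a centered Gaussian stationary field on $\R^d$, $d\ge1$, with unit variance, covariance kernel $r$ and spectral measure $\rho$, so that $r(t)=\int e^{i\lm\cdot t}d\rho(\lm)$. Fix a compact convex set $\Omega$ with the origin in its interior. For a closed interval $I\ne\R$ with non-empty interior, put
\[
L_T(I)=-\log\P\big(f(x)\in I\text{ for all }x\in T\Omega\big).
\]
This is the cost of a \emph{persistence} event when $I$ is a half-line, and of a \emph{ball} event when $I=[-u,u]$. The problem of determining its growth from $\rho$ goes back to Rice and Slepian \cite{Slepian}.

For $d=1$, Feldheim, Feldheim and Mukherjee \cite{FFM} showed that the persistence exponent $\lim L_T/T$ exists when $\rho$ has a positive density at the origin. They also identified two reasons for an exponent to vanish: the persistence exponent is zero if this density is infinite, and the ball exponent is zero exactly when $\rho$ is purely singular. In these cases the exponent no longer tells us the size of the probability. For the first case, sharp asymptotics were recently found by Feldheim, Feldheim and Muirhead \cite{FFMu}, for measures which have an absolutely continuous component and no singular continuous one. To our knowledge no sharp rate was known in the second case, even for the random plane wave.

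Here we prove one formula which covers both mechanisms, their mixtures, and all barriers $I$. It says that, outside the exponential regime, $L_T(I)$ is asymptotically the least relative entropy of a \emph{Gaussian} field which keeps a suitable number of standard deviations away from the barrier.

\subsection{Main results}

We always assume that
\begin{equation}\label{eq:moment}
\int|\lm|^{2\beta}d\rho(\lm)<\infty\quad\text{for some }\beta\in(0,1].
\end{equation}
Let $H$ be the real Hilbert space of those $w\in L^2(\rho)$ with $w(-\lm)=\overline{w(\lm)}$, and let $e_x(\lm)=e^{i\lm\cdot x}$. Then $f(x)=\xi(e_x)$, where $\xi$ is the isonormal process on $H$.

A \emph{tilt} is a pair $(h,A)$, where $h\in H$ and $A$ is a self-adjoint operator on $H$ such that $0<A\le1$ and $1-A$ has finite rank. It defines the Gaussian field $x\mapsto\ip h{e_x}+\xi(Ae_x)$, whose mean and standard deviation we write as
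\[
h(x)=\ip h{e_x},\qquad \si(x)=\|Ae_x\|.
\]
The relative entropy of $h+A\xi$ with respect to $\xi$ is
\[
\cE(h,A)=\tfrac12\|h\|^2+\tr\chi(A^2),\qquad\text{where }\chi(s)=\tfrac12(s-1-\log s).
\]
We call the tilt \emph{$(T,I,z)$-admissible} if $h(x)\pm z\si(x)\in I$ for all $x\in T\Omega$, and we define
\[
\Phi_T(I)=\inf\Big\{\cE(h,A)+T^de^{-z^2/2}\ :\ z\ge1,\ (h,A)\text{ is }(T,I,z)\text{-admissible}\Big\}.
\]
No probability appears in this definition, and for each $z$ it is a convex minimization problem. Write $I^\ep=I+[-\ep,\ep]$.

\begin{thm}\label{thm:main}
Suppose that $r(t)=o(\log^{-4}|t|)$ as $|t|\to\infty$. For every $I$ and $\ep\in(0,1)$ there is a constant $C$ such that the following hold for all $T\ge1$.
\begin{enumerate}[{\rm (I)}]
\item $L_T(I^\ep)\le C\,\Phi_T(I)$ \ and \ $\Phi_{(1-\ep)T}(I^\ep)\le C\,L_T(I)$.
\item If $\Phi_T(I)\notin[T^d/C,\,CT^d]$, then $L_T(I^\ep)\le(1+\ep)\,\Phi_T(I)$.
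\item If $L_T(I)\notin[T^d/C,\,CT^d]$, then $\Phi_{(1-\ep)T}(I^\ep)\le(1+\ep)\,L_T(I)$.
\end{enumerate}
\end{thm}

\begin{rmk}
Let $I^{-\ep}$ be obtained by moving the finite endpoints of $I$ inwards by $\ep$. Suppose that $\Phi_T(I)/T^d$ tends to $0$ or to $\infty$, and that $\limsup_T\Phi_T(I^{-\ep})/\Phi_{(1-\ep)T}(I^\ep)\to1$ as $\ep\to0$. Then the theorem gives
\[
L_T(I)\sim\Phi_T(I).
\]
The main difficulty lies in Part (III) for small $L_T(I)/T^d$. The theorem does not give the value of an exponent which is finite and positive.
\end{rmk}

\begin{rmk}
Some assumption on $r$ is needed: for $r(t)=\cos t$ and $I=[-1,1]$, the cost $L_T$ stays bounded while $\Phi_T\to\infty$. We do not claim that the power $4$ is optimal. The proof uses decay only through
\[
M_T(\tau)=\big|\{t:\ |t|\le2T\diam\Omega,\ |r(t)|>\tau\}\big|.
\]
For the applications below, the weaker condition
\begin{equation}\label{eq:weak}
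M_T(\log^{-4}T)=T^{o(1)}
\end{equation}
is the natural one. It holds for many kernels which do not tend to zero.
\end{rmk}

We evaluate the formula in three settings. The first is a singularity at the origin. Let
\[
\Capa(T)=\inf\{\|h\|^2:\ h(x)\ge1\text{ on }T\Omega\}.
\]
Let $\underline d(\lm)$ and $\overline d(\lm)$ be the lower and upper limits of $\log\rho(B(\lm,s))/\log s$ as $s\to0$.

\begin{thm}\label{thm:origin}
Assume \eqref{eq:weak}, and suppose that $\Capa(T)$ is regularly varying with index $\al\in[0,d)$. Suppose also that $\rho$-almost every $\lm$ satisfies $\underline d(\lm)>\al$ or $\overline d(\lm)<\al$. Then, for every $\ell\in\R$,
\[
L_T([\ell,\infty))=\big(m_\al(d-\al)+o(1)\big)\Capa(T)\log T,\qquad\text{where } m_\al=\rho\{\lm:\underline d(\lm)>\al\}.
\]
\end{thm}

In \cite{FFMu} this asymptotic is proved, without assuming \eqref{eq:weak}, for measures with no singular continuous component, and the constant there is the absolutely continuous mass. That paper also shows that a singular continuous component can make the constant oscillate. Theorem~\ref{thm:origin} identifies what decides the constant: a part of the spectrum contributes if its dimension exceeds $\al$, and does not contribute if its dimension is smaller.

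The other two settings have purely singular spectrum. There the leading cost comes from the contraction $A$.

\begin{thm}\label{thm:wave}
Let $d\ge2$, let $\rho$ be uniform on the unit sphere, and let $\Omega$ be the unit ball. If $u>0$ and $[-u,u]\subseteq I\subseteq[-u,\infty)$, then
\[
L_T(I)=\frac{T^{d-1}}{(d-1)!}\Big(\log\log T+\log\frac2{eu^2}+o(1)\Big).
\]
\end{thm}

\begin{thm}\label{thm:cantor}
Let $d=1$, $\Omega=[-1,1]$ and $\al\in(0,1)$. Suppose that $\rho$ is compactly supported and Ahlfors regular, that is, $\rho(B(\lm,s))\asymp s^\al$ for $\lm\in\supp\rho$ and $0<s\le1$. If $0$ lies in the interior of $I$ or in $\supp\rho$, then
\[
L_T(I)\asymp T^\al(\log\log T)^{2-\al}\qquad\text{as }T\to\infty.
\]
\end{thm}

\subsection{Background}

\subsubsection{Sub-exponential persistence}
Bolthausen, Deuschel and Zeitouni \cite{BDZ} found the asymptotic cost of a hard wall for the lattice free field in dimension $d\ge3$. Dembo and Mukherjee \cite{DM} found its order for processes with non-negative, non-summable correlations. The spectral theory was developed in \cite{FFN,FFM,FFMu}. In the sub-exponential results of these works the field persists by rising, which in our notation is the choice $A=1$. The matching bound in \cite{FFMu} comes from a decoupling inequality, applied to a short-range part of the field. A purely singular spectrum has no such part.

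\subsubsection{Intersections of slabs}
Gluskin \cite{Gluskin} and Ball and Pajor \cite{BP} bounded from below the volume of an intersection of $m$ slabs in $\R^k$, with a loss of order $\sqrt{1+\log(m/k)}$ per dimension. A Gaussian version appears in \cite[Section 2.1]{FFM}, with a proof credited to Gurel-Gurevich: contract, then apply the Khatri--\v Sid\'ak inequality. It is used there to show that singular spectra have ball exponent zero. Our upper bound on $L_T$ refines this argument, and our lower bound shows that the refinement is asymptotically sharp.

Minimizing free energy over Gaussian measures is a familiar heuristic, known in physics as the self-consistent harmonic approximation. For ball events, minimizing $\cE$ at fixed $z$ is akin to the Gaussian rate--distortion problem, with the distortion constrained at every point. Among recent works on small balls in other settings, we mention the solution of the Brownian sheet problem by Bilyk, Neumayer and Ullrich \cite{BNU} and the general characterizations of Mourtada \cite{Mourtada}.

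\subsection{Comparison lemmata for tilts}

All four theorems rest on two non-asymptotic statements, which need no decay of $r$. Their constants depend only on $\rho$, $\beta$ and $\Omega$. The first turns a tilt into a strategy for staying in $I$.

\begin{lem}[from a tilt to a probability]\label{lem:upper}
Let $T,z\ge1$ and $0<\eta\le1$. If $(h,A)$ is $(T,I,z)$-admissible, then
\[
\sqrt{L_T(I^\eta)}\le\sqrt{\cE(h,A)}+\sqrt{C(z/\eta)^{d/\beta}\,T^de^{-z^2/2}}.
\]
\end{lem}

The second extracts a tilt from the conditioned field.

\begin{lem}[from a probability to a tilt]\label{lem:lower}
Let $T\ge1$ and $0<\eta\le\frac12$, and suppose that $L=L_T(I)<\infty$.
\begin{enumerate}[{\rm (I)}]
\item There is a $(T,I^\eta,1)$-admissible tilt with $\cE\le L$.
\item There is $c=c(\Omega)>0$ with the following property. If $z\ge2$, $\tau=c\,\eta^{6d+6}z^{-7}$ and
\begin{equation}\label{eq:budget}
L\le\frac{\tau^2}{M_T(\tau)}\,T^de^{-z^2/2},
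\end{equation}
then there is a $((1-\eta)T,I^\eta,z)$-admissible tilt with $\cE\le(1+\eta)L$.
\end{enumerate}
\end{lem}

To prove Part (II), we transport the Gaussian measure onto the conditioned one and keep the affine part of the transport map. This is a tilt with entropy at most $L$. If it came too close to the barrier, the non-linear part of the map would have to remove all of its excursions of $z$ standard deviations. Once their linear parts are subtracted, the indicators of these excursions are nearly orthogonal, and the non-linear part of the map is too small to remove so many of them.

\subsection{Examples}
\begin{enumerate}
\item \textbf{Random plane wave.} For $d=2$ and $r(t)=J_0(|t|)$, Theorem~\ref{thm:wave} reads
\[
\P\big(f\ge-u\text{ on }B(0,T)\big)=\Big(\frac{eu^2+o(1)}{2\log T}\Big)^T.
\]

\item \textbf{Cantor kernels.} The kernel $\prod_{k\ge1}\frac13(1+2\cos(2t/5^k))$ has a regular spectral measure of dimension $\al=\log3/\log5$, with $0$ in its support. The cost of staying positive therefore has order $T^\al(\log\log T)^{2-\al}$. An absolutely continuous measure with the same growth at the origin gives $T^\al\log T$ \cite{FFN}.

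\item \textbf{A mixed spectrum.} Let $d\ge2$ and $0<\al<d$. Give mass $1-p$ to a density proportional to $|\lm|^{\al-d}$ on the unit ball, and mass $p\in(0,1)$ to the uniform measure on the unit sphere. The capacity of balls is regularly varying with index $\al$ \cite[Section 1.2]{FFMu}. Theorem~\ref{thm:origin} applies with $m_\al=1$ if $\al<d-1$, and with $m_\al=1-p$ if $\al>d-1$.
\end{enumerate}

\subsection{Outline of the paper}
Section~\ref{sec:prelim} collects the tools. Section~\ref{sec:lemmas} proves the two comparison lemmata; its core is Proposition~\ref{prop:core}, which concerns arbitrary Gaussian vectors. Theorems~\ref{thm:main} and~\ref{thm:origin} are deduced in Section~\ref{sec:formula}, and Theorems~\ref{thm:wave} and~\ref{thm:cantor} in Section~\ref{sec:singular}.

\section{Preliminaries}\label{sec:prelim}

The letters $c,C$ denote positive constants which may change from line to line.

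\subsection{Classical Gaussian tools}

We use Dudley's bound and the Borell--TIS inequality \cite{AT}. We also use Royen's theorem \cite{Royen} that symmetric convex events are positively correlated under a centered Gaussian measure.

Let $Z,Z'$ be jointly Gaussian standard normal variables with correlation $c\in[0,1]$, let $z\ge2$, and put $p=\P(Z>z)$. Standard tail bounds and hypercontractivity give
\begin{equation}\label{eq:tail}
p\ge\max\Big\{e^{-z^2},\ \frac{e^{-z^2/2}}{4z}\Big\},\qquad \P(Z>z,\,Z'>z)\le p^{2/(1+c)}.
\end{equation}

The next statement is the transport proof of Talagrand's inequality \cite{Talagrand,CE}, with the affine part of the map kept separate.

\begin{prop}\label{prop:transport}
Let $\xi$ be a standard Gaussian vector in $\R^k$, with law $\gamma$. Let $K$ be a closed convex set with $\gamma(K)>0$. There are a tilt $(h,A)$ on $\R^k$ and a vector $Y=Y(\xi)$, whose coordinates are orthogonal to all affine functions of $\xi$, such that $h+A\xi+Y$ has law $\gamma(\,\cdot\mid K)$ and
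\[
\cE(h,A)+\tfrac12\E|Y|^2\le-\log\gamma(K).
\]
\end{prop}

\begin{proof}
Let $X$ be the Brenier map from $\gamma$ to $\gamma(\,\cdot\mid K)$. By Caffarelli's contraction theorem \cite{Caffarelli}, $X$ is Lipschitz, and $\nabla X$ is symmetric with $0\le\nabla X\le1$. The Monge--Amp\`ere equation holds almost everywhere \cite{McCann}, and reads
\[
-\log\gamma(K)=\tfrac12|X(\xi)|^2-\tfrac12|\xi|^2-\log\det\nabla X(\xi).
\]
Set $h=\E X$, $A=\E\nabla X$ and $Y=X-h-A\xi$, so that $0<A\le1$. Gaussian integration by parts shows that $Y$ is orthogonal to affine functions. Hence $\E|X|^2=|h|^2+\tr A^2+\E|Y|^2$. Take expectations in the display, and use $\E\log\det\nabla X\le\log\det A$.
\end{proof}

\subsection{Operations on tilts}

\begin{obs}[scaling]\label{obs:scale}
If $(h,A)$ is $(T,I,z)$-admissible and $s\ge1$, then $(sh,A)$ is $(T,sI,sz)$-admissible and $\cE(sh,A)\le s^2\cE(h,A)$.
\end{obs}

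\begin{obs}[contracting a subspace]\label{obs:contract}
Let $V\subset H$ be finite-dimensional. Let $A$ equal $a\in(0,1]$ on $V$ and $1$ on $V^\perp$. Then $\tr\chi(A^2)=\chi(a^2)\dim V$ and $\si(x)^2\le a^2+\dist(e_x,V)^2$.
\end{obs}

We often obtain $V$ by projecting a complex subspace of $L^2(\rho)$ onto $H$. This at most doubles the dimension and does not increase the distance to $e_x$.

The next observation plays the role of the smoothing lemma of \cite{FFM}.

\begin{obs}[averaging]\label{obs:average}
Let $(h,A)$ be a tilt and let $\pi$ be a finitely supported probability measure on $\R^d$. There is a tilt $(\bar h,\bar A)$ with $\cE(\bar h,\bar A)\le\cE(h,A)$ and
\[
\bar h(x)=\int h(x+y)\,d\pi(y),\qquad\bar\si(x)\le\int\si(x+y)\,d\pi(y).
\]
\end{obs}

\begin{proof}
Let $U_y$ be multiplication by $e_y$. Take $\bar h=\int U_y^*h\,d\pi$ and $\bar A=\int U_y^*AU_y\,d\pi$. The functional $\cE$ is invariant under orthogonal maps, and it is convex because $a\mapsto\chi(a^2)$ is convex.
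\end{proof}

\subsection{Eigenvalue estimates}

For a probability measure $\nu$ on $\R^d$, let $K_\nu=\int e_x\otimes e_x\,d\nu(x)$, an operator on $H$.

\begin{lem}\label{lem:water}
Suppose that $K_\nu$ has $N$ eigenvalues which are at least $\omega$. If a tilt satisfies $\int\si^2d\nu\le s\le N\omega$, then $\cE\ge N\chi\big(\frac s{N\omega}\big)$.
\end{lem}

\begin{proof}
Let $w_1,\dots,w_N$ be corresponding orthonormal eigenvectors. Then $s\ge\tr(A^2K_\nu)\ge\omega\sum_j\ip{A^2w_j}{w_j}$. Since $\chi\ge0$, we also have $\cE\ge\sum_j\ip{\chi(A^2)w_j}{w_j}$. The claim follows because $\chi$ is convex and decreasing on $(0,1]$.
\end{proof}

\begin{lem}\label{lem:schur}
Let $D\subset\R^d$ be bounded, and let $\mu$ be a finite measure with $\mu(B(\lm,1/T))\le b$ for all $\lm$. Then
\[
T^{-d}\int_{TD}\Big|\int e^{i\lm\cdot x}w(\lm)\,d\mu(\lm)\Big|^2dx\le C_D\,b\,\|w\|^2_{L^2(\mu)}.
\]
\end{lem}

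\begin{proof}
Bound $\ind_{TD}$ by $C_De^{-|x|^2/2T^2}$ and integrate in $x$. This produces the kernel $e^{-T^2|\lm-\lm'|^2/2}$, whose integral against $d\mu(\lm')$ is at most $Cb$. Apply Schur's test.
\end{proof}

\section{Proofs of the comparison lemmata}\label{sec:lemmas}

\subsection{Proof of Lemma \ref{lem:upper}: from a tilt to a probability}

Write $g(x)=\xi(Ae_x)$ and $\cE=\cE(h,A)$. By \eqref{eq:moment}, $\|Ae_x-Ae_y\|\le C|x-y|^\beta$. Define $\delta$ by $\delta^\beta=c\eta/z$. Cover $T\Omega$ by at most $C(T/\delta)^d$ balls $B(x_i,\delta)$, and consider the events
\[
\{|g(x_i)|\le z\si(x_i)\},\qquad\Big\{\sup_{B(x_i,\delta)}|g-g(x_i)|\le\eta/2\Big\}.
\]
If $c$ is small, each has probability at least $1-e^{-z^2/2}\ge\exp(-2e^{-z^2/2})$; for the second this follows from Dudley's bound and the Borell--TIS inequality. By Royen's theorem, the intersection $E$ of all these events satisfies
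\[
\P(E)\ge e^{-n},\qquad n=C(z/\eta)^{d/\beta}T^de^{-z^2/2}.
\]
For small $c$ we also have $z|\si(x)-\si(x_i)|\le\eta/2$ on $B(x_i,\delta)$. Thus, on $E$, we have $h(x)+g(x)\in I^\eta$ throughout $T\Omega$.

The map $\xi\mapsto h+A\xi$ alters only finitely many coordinates. Changing variables in those coordinates and using Jensen's inequality, we get
\[
e^{-L_T(I^\eta)}\ge\E[e^{-W}\ind_E]\ge e^{-n-\E[W\mid E]}.
\]
Here, with $B=1-A^2$,
\[
W=\cE+\xi(Ah)+W_0,\qquad W_0=\tfrac12\big(\tr B-\ip{B\xi}\xi\big).
\]
The term $\xi(Ah)$ has conditional mean zero, since $E$ is symmetric. Let $b_j$ be the eigenvalues of $B$. As $\chi(1-b)\ge b^2/4$, for $t>0$ we have
\[
\log\E e^{tW_0}=\tfrac12\sum_j\big(tb_j-\log(1+tb_j)\big)\le\tfrac{t^2}4\sum_jb_j^2\le t^2\cE.
\]
Therefore $\E[W_0\mid E]\le\inf_{t>0}(t\cE+n/t)=2\sqrt{\cE n}$, and $L_T(I^\eta)\le(\sqrt\cE+\sqrt n)^2$.\qed

\subsection{An auxiliary result on Gaussian vectors}

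Let $a<b$ be the endpoints of $I$, one of which may be infinite. The amount by which $[t-s,t+s]$ protrudes from $I$ is
\[
\ex(t,s)=\max\{0,\ t+s-b,\ a-t+s\}.
\]
This function is jointly convex, and non-decreasing in $s$.

\begin{prop}\label{prop:core}
Let $z\ge2$, $0<\ep\le1$ and $\tau=\ep^6z^{-7}/30$. Let $e_1,\dots,e_m$ be unit vectors in $\R^k$ such that, for each $i$, at most $M$ indices $j$ satisfy $|\ip{e_i}{e_j}|>\tau$. Suppose that
\[
\P\big(\ip\xi{e_i}\in I\text{ for all }i\big)\ge e^{-n},\qquad\text{where}\quad0<n\le\frac{\tau^2}M\,me^{-z^2/2}.
\]
Then there is a tilt $(h,\tilde A)$ on $\R^k$ with
\[
\cE(h,\tilde A)\le(1+\ep)n\qquad\text{and}\qquad\sum_{i=1}^m\ex\big(\ip h{e_i},z|\tilde Ae_i|\big)\le4\ep m.
\]
\end{prop}

\begin{proof}
Apply Proposition~\ref{prop:transport} to $K=\{x:\ip x{e_i}\in I\text{ for all }i\}$. It gives $X=h+A\xi+Y$ with values in $K$, where $\cE(h,A)\le n$ and $\E|Y|^2\le2n$. Put $h_i=\ip h{e_i}$ and $\kappa=\ep/z$. Since $h=\E X\in K$, we have $h_i\in I$.

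\medskip\noindent\textbf{Step 1: removing the dominant directions.}
The operator $\sum_iAe_i\otimes Ae_i$ has trace at most $m$. Let $\Pi$ be the projection onto its eigenspaces with eigenvalue above $\omega=m/(\ep\kappa n)$, so that $\rank\Pi\le\ep\kappa n$. Set $v_i=(1-\Pi)Ae_i$ and $s_i=|v_i|$. Then
\begin{equation}\label{eq:bessel}
\sum_j\ip w{v_j}^2\le\omega|w|^2\qquad\text{for all }w\in\R^k.
\end{equation}
Define $\tilde A=\big(A(1-\Pi+\kappa^2\Pi)A\big)^{1/2}$. We have $\tilde A^2\le A^2$ and $\det\tilde A=\kappa^{\rank\Pi}\det A$, whence
\[
\cE(h,\tilde A)\le n+\ep n\kappa\log(1/\kappa)\le(1+\ep)n.
\]
Moreover $z|\tilde Ae_i|\le zs_i+\ep$, and $\ex(h_i,zs_i)\le\ep$ whenever $s_i<\kappa$. It therefore suffices to show, when $b<\infty$, that
\begin{equation}\label{eq:goal}
\Delta:=\sum_{i\in S}(h_i+zs_i-b)\le\ep m,\qquad\text{where }S=\{i:\ s_i\ge\kappa,\ h_i+zs_i>b\}.
\end{equation}
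The corresponding bound at the endpoint $a$ follows on replacing every $e_i$ by $-e_i$.

\medskip\noindent\textbf{Step 2: testing against high excursions.}
For $i\in S$ let $Z_i=\ip\xi{v_i}/s_i$. These are standard normal variables; denote their correlations by $c_{ij}$. Let $\psi=p^{-1}\ind_{(z,\infty)}$, with $p$ as in \eqref{eq:tail}. Let $\psi_0$ be $\psi$ minus its Gaussian $L^2$-projection onto affine functions.

The covariance of $\ip{A\xi}{e_i}$ with $Z_i$ is $s_i$. Since $\ip X{e_i}\le b$, and $Y$ is orthogonal to affine functions,
\[
b\ge\E\big[\psi(Z_i)\ip X{e_i}\big]=h_i+s_i\,\E[Z_i\mid Z_i>z]+\E\big[\psi_0(Z_i)\ip Y{e_i}\big].
\]
The middle term is at least $zs_i$. Summing over $S$ and applying the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:cs}
\Delta^2\le\E|Y|^2\cdot\E\Big|\sum_{i\in S}\psi_0(Z_i)e_i\Big|^2\le2n\sum_{i,j\in S}\ip{e_i}{e_j}F(c_{ij}).
\end{equation}
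Here $F(c)=\sum_{l\ge2}\psi_l^2c^l$, where $\psi_l$, $l\ge2$, are the normalized Hermite coefficients of $\psi$. By \eqref{eq:tail},
\[
F(z^{-2})\le p^{2/(1+z^{-2})-2}\le p^{-2/z^2}\le e^2.
\]
The series for $F$ has non-negative coefficients and starts at $l=2$, and $F(1)\le1/p$. Hence
\begin{equation}\label{eq:F}
|F(c)|\le e^2z^4c^2\quad\text{if }|c|\le z^{-2},\qquad\qquad|F(c)|\le4ze^{z^2/2}\quad\text{if }|c|\le1.
\end{equation}

\medskip\noindent\textbf{Step 3: counting strongly correlated pairs.}
Call a pair $(i,j)\in S^2$ \emph{close} if $|\ip{e_i}{e_j}|>\tau$ or $|c_{ij}|>z^{-2}$. We must show that the unknown contraction $A$ creates few close pairs. For this we use the Hal\'asz--Montgomery argument \cite{Montgomery}.

Fix $i$, and suppose that $q$ indices $j\in S$ have $|c_{ij}|>z^{-2}$. The vector $w=Av_i/s_i$ has norm at most $1$, and $\ip w{e_j}=c_{ij}s_j$. Summing over these $q$ indices with suitable signs, we get
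\[
(q\kappa z^{-2})^2\le\Big|\sum\pm e_j\Big|^2\le qM+q^2\tau.
\]
Since $\tau\le\frac12\kappa^2z^{-4}$, this forces $q\le2Mz^6/\ep^2$. So there are at most $3mMz^6/\ep^2\le mM/\tau$ close pairs.

\medskip\noindent\textbf{Step 4: conclusion.}
By \eqref{eq:F} and the bound on $n$, the close pairs contribute to the right-hand side of \eqref{eq:cs} at most
\[
2n\cdot\frac{mM}\tau\cdot4ze^{z^2/2}\le8\tau zm^2\le\tfrac12\ep^2m^2.
\]
By \eqref{eq:bessel}, $\sum_{i,j\in S}c_{ij}^2\le m\omega/\kappa^2$. So the remaining pairs contribute at most
\[
2n\cdot\tau e^2z^4\cdot\frac{m\omega}{\kappa^2}=\frac{2e^2\tau z^7}{\ep^4}\,m^2\le\tfrac12\ep^2m^2.
\]
This proves \eqref{eq:goal}.
\end{proof}

\subsection{Proof of Lemma \ref{lem:lower}: from a probability to a tilt}

We keep $T,\eta,z$ fixed and work on the grid $G=\delta\Z^d\cap T\Omega$, with $\delta$ as small as needed. Let $m=|G|\sim|\Omega|(T/\delta)^d$. The probability that $f\in I$ on $G$ is at least $e^{-L}$. A tilt on the span of $\{e_x\}_{x\in G}$ extends to $H$ by letting $A=1$ on the orthogonal complement.

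For tilts with $\cE\le2L$, the functions $h(x)$ and $\si(x)$ have a modulus of continuity which does not depend on $\delta$. Hence a bound on $\ex(h(x),z\si(x))$ at the grid points of a dilate of $\Omega$ extends to the whole dilate, with an error which tends to zero with $\delta$.

\medskip\noindent\textbf{Part (I).}
Take $X=h+A\xi+Y$ from Proposition~\ref{prop:transport}, applied to the constraints on $G$. For $x\in G$, the variable $\ip X{e_x}$ is log-concave and takes values in $I$. Its mean is $h(x)$ and its variance is at least $\si(x)^2$. A non-negative log-concave variable $U$ satisfies $\E U^2\le2(\E U)^2$ \cite{KPB}, so its standard deviation is at most its mean. Applying this to the distance from each finite endpoint of $I$ gives $h(x)\pm\si(x)\in I$ on $G$. Part (I) follows by taking $\delta$ small.

\medskip\noindent\textbf{Part (II).}
Let $\ep=\eta^{d+1}/9$ and $\tau_0=\ep^6z^{-7}/30$. Choose $c$ so that $\tau\le\tau_0/2$ and $\tau^2\le\tau_0^2|\Omega|/2$. Since $r$ is uniformly continuous, for small $\delta$ each $x\in G$ has at most $M=\delta^{-d}M_T(\tau)$ points $y\in G$ with $|r(x-y)|>\tau_0$. By \eqref{eq:budget}, Proposition~\ref{prop:core} applies with $n=L$ and threshold $\tau_0$. It gives a tilt with $\cE\le(1+\eta)L$ and
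\[
\sum_{x\in G}\ex(h(x),z\si(x))\le4\ep m.
\]
Average this tilt, as in Observation~\ref{obs:average}, over the uniform measure on $\Gamma=\delta\Z^d\cap\eta T\Omega$. For small $\delta$ we have $|\Gamma|\ge\eta^dm/2$. If $x$ is a grid point of $(1-\eta)T\Omega$, then $x+\Gamma\subset G$. By convexity and monotonicity of $\ex$,
\[
\ex(\bar h(x),z\bar\si(x))\le\frac{4\ep m}{|\Gamma|}\le\frac89\,\eta.
\]
Thus the averaged tilt is $((1-\eta)T,I^\eta,z)$-admissible once $\delta$ is small.\qed

\section{The variational formula}\label{sec:formula}

\subsection{Proof of Theorem \ref{thm:main}: comparison of $L_T$ and $\Phi_T$}

Choose $\eta\in(0,\ep/2)$ so small that $s=1+\eta$ satisfies
\[
(sI)^\eta\cup s^2I^\eta\subseteq I^\ep,\qquad s^5+\eta\le1+\ep.
\]
Then also $(s+\eta)^2\le1+\ep$.

\medskip\noindent\textbf{Bounding $L_T$.}
Let $(h,A)$ be $(T,I,z)$-admissible and put $V=\cE(h,A)+T^de^{-z^2/2}$. Observation~\ref{obs:scale} and Lemma~\ref{lem:upper} give
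\[
\sqrt{L_T(I^\ep)}\le s\sqrt V+q(z)\sqrt{T^de^{-z^2/2}},\qquad q(z)^2=C(sz/\eta)^{d/\beta}e^{-(s^2-1)z^2/2}.
\]
The function $q$ is bounded, so $L_T(I^\ep)\le CV$. If $V/T^d$ is large enough, the last term is at most $\eta\sqrt V$. The same holds if $V/T^d$ is small enough, since then $z$ is large and $q(z)\le\eta$. Letting $V$ decrease to $\Phi_T(I)$, we obtain the first half of Part (I), and Part (II).

\medskip\noindent\textbf{Bounding $\Phi_T$.}
Let $L=L_T(I)<\infty$ and $Q=T^d/L$. By Lemma~\ref{lem:lower}(I),
\[
\Phi_{(1-\ep)T}(I^\ep)\le(1+Q)L.
\]
This is enough when $Q$ is small or bounded. It remains to prove Part (III) for large $Q$.

Put $z=s^{-1}\sqrt{2\log Q}$. The decay of $r$ gives, uniformly in $T$,
\[
M_T(\tau)\le\exp(C\tau^{-1/4})\le\exp(C_\eta z^{7/4}).
\]
Condition \eqref{eq:budget} reads $M_T(\tau)/\tau^2\le e^{(s^2-1)z^2/2}$, so it holds for large $Q$. Apply Lemma~\ref{lem:lower}(II), followed by Observation~\ref{obs:scale} with factor $s^2$. We obtain a $((1-\eta)T,I^\ep,s\sqrt{2\log Q})$-admissible tilt with $\cE\le s^5L$. Consequently, for large $Q$,
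\[
\Phi_{(1-\ep)T}(I^\ep)\le s^5L+T^dQ^{-s^2}\le(1+\ep)L.
\]
Taking $C$ to be the largest of the constants which occurred completes the proof.\qed

\subsection{Proof of Theorem \ref{thm:origin}: a singularity at the origin}

Write $L=L_T([\ell,\infty))$ and fix a small $\eta>0$. Note that $\Capa(T)=T^{\al+o(1)}$.

\medskip\noindent\textbf{Upper bound.}
Choose $\al'<\al$, $s_0>0$ and a set $E_-$, possibly empty, such that $\rho(E_-)\ge1-m_\al-\eta$ and $\rho(B(\lm,s))\ge s^{\al'}$ for all $\lm\in E_-$ and $s\le s_0$. For $s=1/(T\log T)$, we can split $E_-$ into at most $s^{-\al'}$ pieces of diameter at most $4s$. Consider the functions which are constant on each piece and vanish off $E_-$. They give a subspace $V\subset H$ with
\[
\dim V=o(\Capa(T)),\qquad\dist(e_x,V)^2\le m_\al+\eta+o(1)\quad\text{on }T\Omega.
\]
Observation~\ref{obs:contract} with $a=\eta$ gives $A$ with $\si^2\le m_\al+3\eta$ on $T\Omega$ and $\tr\chi(A^2)=o(\Capa(T))$.

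Take $z^2=2(d-\al+\eta)\log T$. Let $h$ be the minimizer for $\Capa(T)$, multiplied by $|\ell|+1+z\sqrt{m_\al+3\eta}$. The tilt $(h,A)$ is $(T,[\ell+1,\infty),z)$-admissible, and $T^de^{-z^2/2}=T^{\al-\eta}$. By Lemma~\ref{lem:upper},
\[
L\le\big((m_\al+3\eta)(d-\al+\eta)+o(1)\big)\Capa(T)\log T.
\]

\medskip\noindent\textbf{Lower bound.}
We may assume $m_\al>\eta$. Take $z^2=2(d-\al-\eta)\log T$. Then $\tau\ge\log^{-4}T$ for large $T$, so \eqref{eq:budget} follows from \eqref{eq:weak} and the upper bound. Let $(h,A)$ be the tilt from Lemma~\ref{lem:lower}(II).

Choose $\al''>\al$, $s_0>0$ and a symmetric set $E_+$ of mass $m'\ge m_\al-\eta$, such that $\rho(B(\lm,s))\le s^{\al''}$ for all $\lm\in E_+$ and $s\le s_0$. Let $P$ be multiplication by $\ind_{E_+}$. Then
\[
\sqrt{m'}\,\si(x)\ge\ip{Ae_x}{Pe_x}\ge m'-\|(1-A)Pe_x\|.
\]
Since $\chi(a^2)\ge(1-a)^2$ on $(0,1]$, we have $\tr(1-A)^2\le\cE\le2L$. Applying Lemma~\ref{lem:schur}, with $\mu=\rho|_{E_+}$, to each eigenvector of $1-A$ gives
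\[
T^{-d}\int_{T\Omega}\|(1-A)Pe_x\|^2dx\le CT^{-\al''}L\longrightarrow0.
\]
Now $h(x)\ge\ell-\eta+z\si(x)$ on $(1-\eta)T\Omega$. So the average of $h(x+y)$ over $y\in\eta T\Omega$ is at least $z(\sqrt{m'}-o(1))$, uniformly in $x\in(1-2\eta)T\Omega$. This average corresponds to an element of $H$ of norm at most $\|h\|$. Hence
\[
(1+\eta)L\ge\tfrac12\|h\|^2\ge(m'-o(1))(d-\al-\eta)\Capa((1-2\eta)T)\log T.
\]
Use regular variation and let $\eta\to0$.\qed

\section{Purely singular spectra}\label{sec:singular}

\subsection{Proof of Theorem \ref{thm:wave}: monochromatic waves}

Here $H=\bigoplus_kH_k$, where $H_k$ is $i^k$ times the space of real spherical harmonics of degree $k$. We have
\[
\sum_{k\le R}\dim H_k=(1+O(1/R))N_R,\qquad N_R:=\frac{2R^{d-1}}{(d-1)!}.
\]
We first find a measure on the ball which gives nearly the same weight to almost all of these modes. The Bessel identities used below are in \cite{Watson}.

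\begin{lem}\label{lem:flat}
Let $\nu$ be the probability measure on $B(0,R)$ with density proportional to $(R^2-|x|^2)^{-1/2}$. Then $K_\nu$ acts on $H_k$ as multiplication by
\[
\omega_k=\frac1{N_R}\int_0^{2R}J_{2k+d-2}(t)\,dt.
\]
If $2k+d-2\le2(1-\eta)R$, where $0<\eta<1$, then $|N_R\,\omega_k-1|\le4\eta^{-1}R^{-1/3}$.
\end{lem}

\begin{proof}
Put $n=2k+d-2$. By the Funk--Hecke formula, $K_\nu$ acts on $H_k$ as multiplication by $\int\Gamma(\frac d2)^2(2/|x|)^{d-2}J_{n/2}(|x|)^2d\nu(x)$. Substitute $|x|=R\sin\theta$, so that $\theta$ has density proportional to $\sin^{d-1}\theta$ on $[0,\pi/2]$. The duplication formula for $\Gamma$ then gives
\[
\omega_k=\frac{(d-1)!}{R^{d-2}}\int_0^{\pi/2}J_{n/2}(R\sin\theta)^2\sin\theta\,d\theta.
\]
Insert Neumann's formula $J_{n/2}(y)^2=\frac2\pi\int_0^{\pi/2}J_n(2y\cos\phi)\,d\phi$. Under the measure $\frac2\pi\sin\theta\,d\theta\,d\phi$, the variable $\sin\theta\cos\phi$ is a coordinate of a uniform point on an octant of the sphere, and so is uniform on $[0,1]$. The last integral thus equals $\int_0^1J_n(2Rs)\,ds$, proving the first claim.

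Recall that $\int_0^\infty J_n=1$. Landau's bound \cite{Landau} gives $|J_n(t)|\le t^{-1/3}$ for all integers $n$, and hence also $|J_n'(t)|\le t^{-1/3}$. By Bessel's equation, $J_n=-w\,(tJ_n')'$, where $w(t)=t/(t^2-n^2)$. For $t\ge X:=2R$, the function $w$ is decreasing and at most $1/(\eta t)$. Integrating by parts,
\[
\Big|\int_X^\infty J_n\Big|\le X^{2/3}w(X)+\int_X^\infty t^{2/3}|w'|\,dt=2X^{2/3}w(X)+\frac23\int_X^\infty t^{-1/3}w\,dt\le\frac4{\eta X^{1/3}}.\qedhere
\]
\end{proof}

We turn to the theorem. Fix $\ep\in(0,\frac12)$ and put $\eta=1/\log T$.

\medskip\noindent\textbf{Upper bound, for $I=[-u,u]$.}
Let $V=\bigoplus_{k\le(1+\eta)T}H_k$. Truncate the expansion $e^{it\cos\theta}=\sum_ji^jJ_j(t)e^{ij\theta}$ at $|j|\le(1+\eta)T$, and use $|J_j(t)|\le e^{t\sinh\eta-|j|\eta}$. This shows that, for $|x|\le T$,
\[
\dist(e_x,V)\le C\eta^{-1}e^{-\eta^2T/2}.
\]
Take $z^2=2(1+\ep)\log T$, $h=0$, and $A$ as in Observation~\ref{obs:contract} with $a=(u-2\eta)/z$. For large $T$ this tilt is $(T,[-u+\eta,u-\eta],z)$-admissible. Since $T^de^{-z^2/2}=T^{d-1-\ep}$, Lemma~\ref{lem:upper} yields
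\[
L_T([-u,u])\le(1+O(\eta))N_T\,\chi(a^2)+o(N_T)=\frac{N_T}2\Big(\log\frac{2(1+\ep)\log T}{u^2}-1+o(1)\Big).
\]

\medskip\noindent\textbf{Lower bound, for $I=[-u,\infty)$.}
Take $z^2=2(1-\ep)\log T$. Since $|r(t)|\le C|t|^{-1/2}$, both $1/\tau$ and $M_T(\tau)$ are bounded by powers of $\log T$. By the upper bound, \eqref{eq:budget} holds. We get a tilt with $\cE\le(1+\eta)L_T(I)$ and
\[
z\si(x)\le u+\eta+h(x)\qquad\text{for }|x|\le(1-\eta)T.
\]
Average this tilt over the law of simple random walk on $\Z^d$ after $j=\lceil\log^2T\rceil$ steps. As an element of $L^2(\rho)$, $h$ is then multiplied by $(\frac1d\sum_i\cos\lm_i)^j$, which is at most $e^{-cj}$ in absolute value on the unit sphere. As $\|h\|\le T^d$, we get $\|\bar h\|\le\eta$. Therefore $\bar\si\le(u+2\eta)/z$ on $B(0,R)$, where $R=(1-2\eta)T$.

By Lemma~\ref{lem:flat}, $K_\nu$ has $(1-O(\eta))N_T$ eigenvalues which are at least $(1-O(\eta))/N_T$. Since $\eta\log z\to0$, Lemma~\ref{lem:water} gives
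\[
L_T(I)\ge\frac{N_T}2\Big(\log\frac{2(1-\ep)\log T}{u^2}-1+o(1)\Big).
\]
Letting $\ep\to0$ proves the theorem.\qed

\subsection{Proof of Theorem \ref{thm:cantor}: regular fractal spectra}

We need two facts about an Ahlfors regular measure $\rho$. The first is that \eqref{eq:weak} holds. Rossi and Shmerkin \cite[Sections 3.3 and 4.1]{RS} proved that for every $\ep>0$ there is an $n$ with $\rho^{*n}(B(\lm,s))\le Cs^{1-\ep}$ for all $\lm$ and $s$. Lemma~\ref{lem:schur}, with $\mu=\rho^{*n}$ and $w=1$, then gives $\int_{-4T}^{4T}|r|^{2n}\le CT^\ep$. So $M_T(\tau)\le C\tau^{-2n}T^\ep$, which implies \eqref{eq:weak}.

The second is an eigenvalue count.

\begin{lem}\label{lem:count}
Let $k$ be an integer with $1\le k\le R$, and let $\nu$ be uniform on $[-R,R]$. Then $K_\nu$ has at least $cR^\al k^{1-\al}$ eigenvalues which are at least $C^{-k}R^{-\al}$.
\end{lem}

\begin{proof}
Put $\delta=k/R$, and let $D\ge4$ be a large constant. Choose a maximal $D\delta$-separated set $\lm_1<\dots<\lm_q$ in $\supp\rho$, so that $q\ge c(D\delta)^{-\al}$. Write $B_j=B(\lm_j,\delta)$ and $u_j=(\lm-\lm_j)/\delta$. Consider the functions
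\[
F(\lm)=\sum_{j=1}^qp_j(u_j)S(u_j),\qquad S(u)=\Big(\frac{\sin(u/3)}{u/3}\Big)^{3k},
\]
where the $p_j$ are complex polynomials of degree less than $k$. Let $b_j=\max_{[-1,1]}|p_j|$ and $|b|^2=\sum_jb_j^2$. For $|u|\ge1$ we have $|p_j(u)|\le b_j(2|u|)^k$. Hence
\begin{equation}\label{eq:decay}
|p_j(u)S(u)|\le54^kb_j\min\{1,|u|^{-2k}\}\qquad(u\in\R).
\end{equation}
By the Cauchy--Schwarz inequality, this gives $\|F\|^2_{L^2(\R)}\le C^k\delta|b|^2$.

Let $\mu_j$ be the law of $u_j$ under $\rho(\,\cdot\mid B_j)$. It gives mass at most $Cs^\al$ to any interval of length $s$. Thus $\int\log|u-\zeta|\,d\mu_j(u)\ge\log(1+|\zeta|)-C$ for every complex $\zeta$. Summing over the roots of $p_j$ gives $\int\log|p_j|\,d\mu_j\ge\log b_j-Ck$. Since $S\ge2^{-k}$ on $[-1,1]$, Jensen's inequality yields
\[
\|p_j(u_j)S(u_j)\|_{L^2(B_j,\rho)}\ge C_0^{-k}\delta^{\al/2}b_j,
\]
with $C_0$ independent of $D$.

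On $B_i$ we have $|u_j|\ge D|i-j|/2$ for $j\ne i$. By \eqref{eq:decay}, the terms of $F$ with $j\ne i$ sum there to at most $(216/D^2)^k\sum_{j\ne i}b_j|i-j|^{-2}$ in absolute value. For large $D$, Young's inequality therefore gives
\[
\|F\|_{L^2(\rho)}\ge\big(C_0^{-k}-C(216/D^2)^k\big)\delta^{\al/2}|b|\ge\tfrac12C_0^{-k}\delta^{\al/2}|b|.
\]
In particular, the functions $F$ form a space of dimension $qk\ge cR^\al k^{1-\al}$.

Each $F$ is entire of exponential type at most $R$. By the Paley--Wiener theorem, $F=\int e_x\,\phi(x)\,d\nu(x)$, where $\|\phi\|^2_{L^2(\nu)}=\frac R\pi\|F\|^2_{L^2(\R)}\le C^k|b|^2$. So the map $\mathcal S:\phi\mapsto F$, from $L^2(\nu)$ to $L^2(\rho)$, has $qk$ singular values whose squares are at least $C^{-k}R^{-\al}$. Finally, $\mathcal S\mathcal S^*$ is the complexification of $K_\nu$.
\end{proof}

We now prove the theorem. Write $\Lambda=\log\log T$.

\medskip\noindent\textbf{Upper bound.}
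Let $k=\lceil\Lambda\rceil$, and partition $\R$ into intervals of length $k/(10T)$. At most $C(T/k)^\al$ of them meet $\supp\rho$. On each interval, for $|x|\le T$, Taylor's formula approximates $e_x$ by a polynomial of degree less than $k$, with error at most $(k/10)^k/k!\le e^{-k}$. Piecewise polynomials thus give a subspace $V$ with $\dim V\le CT^\al k^{1-\al}$ and $\dist(e_x,V)\le e^{-k}$. Observation~\ref{obs:contract} with $a=e^{-k}$ gives
\[
\tr\chi(A^2)\le CT^\al\Lambda^{2-\al},\qquad\si\le2/\log T\quad\text{on }[-T,T].
\]
Take $z^2=2\log T$, so that $z\si\to0$ uniformly on $[-T,T]$.

If $0$ is interior to $I$, put $h=0$. Otherwise fix an interior point $y$ of $I$ and a small $\delta>0$, and put $h=y\ind_B/\rho(B)$ with $B=B(0,\delta/T)$. Then $|h(x)-y|\le\delta|y|$ on $[-T,T]$, and $\|h\|^2\le C_\delta T^\al$ because $0\in\supp\rho$. In both cases the tilt is $(T,I^{-\eta},z)$-admissible for some fixed $\eta>0$ and all large $T$. Lemma~\ref{lem:upper} gives $L_T(I)\le CT^\al\Lambda^{2-\al}$.

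\medskip\noindent\textbf{Lower bound.}
Take $z^2=(1-\al)\log T$, $\eta=\frac12$ and $R=T/2$. Condition \eqref{eq:budget} follows from \eqref{eq:weak} and the upper bound. As $I$ has a finite endpoint, we obtain a tilt with $\cE\le2L_T(I)$ and $z\si(x)\le|h(x)|+C$ on $[-R,R]$.

Let $\nu$ be uniform on $[-R,R]$. Lemma~\ref{lem:schur} gives $\int h(x)^2d\nu\le CT^{-\al}\|h\|^2\le C\Lambda^2$, and so
\[
\int\si^2d\nu\le s:=\frac{C\Lambda^2}{\log T}.
\]
Apply Lemma~\ref{lem:count} with $k=\lfloor c_1\Lambda\rfloor$, for a small constant $c_1$. It provides $N\ge cT^\al\Lambda^{1-\al}$ eigenvalues which are at least $\omega$, where $N\omega\ge(\log T)^{-1/2}$. For large $T$, Lemma~\ref{lem:water} gives
\[
2L_T(I)\ge N\chi\Big(\frac{C\Lambda^2}{\sqrt{\log T}}\Big)\ge\frac{N\Lambda}5\ge cT^\al\Lambda^{2-\al}.
\]
This completes the proof.\qed

\begin{thebibliography}{99}

\bibitem{AT} R. J. Adler and J. E. Taylor. \emph{Random Fields and Geometry}. Springer, 2007.

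\bibitem{BP} K. Ball and A. Pajor. Convex bodies with few faces. \emph{Proc. Amer. Math. Soc.} 110 (1990).

\bibitem{BNU} D. Bilyk, S. Neumayer and T. Ullrich. The small ball problem for the Brownian sheet: sharp bounds via entropy numbers in $L_\infty$. arXiv:2611.09495.

\bibitem{BDZ} E. Bolthausen, J.-D. Deuschel and O. Zeitouni. Entropic repulsion of the lattice free field. \emph{Comm. Math. Phys.} 170 (1995).

\bibitem{Caffarelli} L. A. Caffarelli. Monotonicity properties of optimal transportation and the FKG and related inequalities. \emph{Comm. Math. Phys.} 214 (2000).

\bibitem{CE} D. Cordero-Erausquin. Some applications of mass transport to Gaussian-type inequalities. \emph{Arch. Ration. Mech. Anal.} 161 (2002).

\bibitem{DM} A. Dembo and S. Mukherjee. Persistence of Gaussian processes: non-summable correlations. \emph{Probab. Theory Related Fields} 169 (2017).

\bibitem{FFMu} N. Feldheim, O. Feldheim and S. Muirhead. Persistence and entropic repulsion of stationary Gaussian fields with spectral singularity at the origin. arXiv:2605.20587.

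\bibitem{FFM} N. Feldheim, O. Feldheim and S. Mukherjee. Persistence and ball exponents for Gaussian stationary processes. arXiv:2112.04820.

\bibitem{FFN} N. Feldheim, O. Feldheim and S. Nitzan. Persistence of Gaussian stationary processes: a spectral perspective. \emph{Ann. Probab.} 49 (2021).

\bibitem{Gluskin} E. D. Gluskin. Extremal properties of orthogonal parallelepipeds and their applications to the geometry of Banach spaces. \emph{Math. USSR-Sb.} 64 (1989).

\bibitem{KPB} S. Karlin, F. Proschan and R. E. Barlow. Moment inequalities of P\'olya frequency functions. \emph{Pacific J. Math.} 11 (1961).

\bibitem{Landau} L. J. Landau. Bessel functions: monotonicity and bounds. \emph{J. London Math. Soc.} 61 (2000).

\bibitem{McCann} R. J. McCann. A convexity principle for interacting gases. \emph{Adv. Math.} 128 (1997).

\bibitem{Montgomery} H. L. Montgomery. Mean and large values of Dirichlet polynomials. \emph{Invent. Math.} 8 (1969).

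\bibitem{Mourtada} J. Mourtada. Quantitative characterization of Gaussian small ball probabilities. arXiv:2611.17071.

\bibitem{RS} E. Rossi and P. Shmerkin. On measures that improve $L^q$ dimension under convolution. \emph{Rev. Mat. Iberoam.} 36 (2020); arXiv:1812.05660.

\bibitem{Royen} T. Royen. A simple proof of the Gaussian correlation conjecture extended to some multivariate gamma distributions. \emph{Far East J. Theor. Stat.} 48 (2014).

\bibitem{Slepian} D. Slepian. The one-sided barrier problem for Gaussian noise. \emph{Bell System Tech. J.} 41 (1962).

\bibitem{Talagrand} M. Talagrand. Transportation cost for Gaussian and other product measures. \emph{Geom. Funct. Anal.} 6 (1996).

\bibitem{Watson} G. N. Watson. \emph{A Treatise on the Theory of Bessel Functions}, 2nd ed. Cambridge University Press, 1944.

\end{thebibliography}

\end{document}
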